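\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\baselineskip=17pt

\title[The remainder in Weyl's law]{On the remainder in Weyl's law for
arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain polynomial lower bounds for the oscillating part $S(T)$ of the
eigenvalue counting function of negatively curved manifolds in every dimension.
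For closed arithmetic hyperbolic $n$-manifolds of classical type, which include
all the orientable arithmetic ones when $n$ is even, we prove that
$S(T)=\Omega_\pm(T^{n/2-1}/\log T)$. To do so we determine the limiting
distribution modulo one of the norms of the closed geodesics, and show that it is
not uniform. We also extend Selberg's bound $\Omega_\pm(T^{1/2}/\log T)$ from
arithmetic surfaces to all compact arithmetic quotients of symmetric spaces of
rank one, and give polynomial lower bounds for non-arithmetic hyperbolic
manifolds in each dimension $n\geq 5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a non-compact symmetric space of rank one and dimension $n$, let $G$
be the identity component of its isometry group, and let
$M=\Gamma\backslash X$, where $\Gamma$ is a torsion-free cocompact lattice in
$G$. We denote the volume entropy of $X$ by $2\rho$, so that $\rho=(n-1)/2$ for
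real hyperbolic space. For $T\geq 0$ let $N(T)$ be the number of Laplace
eigenvalues of $M$ not exceeding $\rho^2+T^2$, and put
$$S(T):=N(T)-\operatorname{vol}(M)\int_0^T\mu(r)\,dr,$$
where $\mu$ is the spherical Plancherel density of $X$. The term that we subtract
contains all the smooth lower order terms in Weyl's law, so that $S(T)$ measures
the fluctuations of the spectrum. B\'erard \cite{Be} proved that
$S(T)\ll T^{n-1}/\log T$, and it is a classical problem to decide how large
$S(T)$ can actually be.

The known lower bounds mostly concern surfaces. For every closed hyperbolic
surface one has\footnote{We write $f=\Omega_\pm(V)$ if $\limsup f/V>0$ and
$\liminf f/V<0$. Implied constants may depend on the manifold and on fixed test
functions.}
$$S(T)=\Omega_\pm\Big(\big(\log T/\log\log T\big)^{1/2}\Big);$$
see Hejhal \cite[Chapter 2]{He} and also Randol \cite{Ra1}. Logarithmic bounds in
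variable curvature are due to Jakobson, Polterovich and Toth \cite{JPT}. Selberg
discovered that much more is true for the arithmetic surfaces attached to
quaternion algebras, namely that
\begin{equation}\label{Eq:Selberg}
S(T)=\Omega_\pm\left(\frac{T^{1/2}}{\log T}\right).
\end{equation}
His proof, given in \cite[Chapter 2, \S 18]{He}, exploits the exponentially large
multiplicities in the length spectrum. These are also the basis of the work of
Luo and Sarnak \cite{LS} on the number variance. The exponent in
\eqref{Eq:Selberg} is optimal according to a conjecture of Randol \cite{Ra2}.

In dimension $n\geq 3$ we do not know of any published lower bound for $S(T)$ by
a positive power of $T$. We shall prove such a bound whenever $\Gamma$ is
arithmetic. For real hyperbolic manifolds we find a second source of
oscillations, unrelated to multiplicities, which gives an exponent growing
linearly with $n$.

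\subsection{Real hyperbolic manifolds}
Let $n\geq 3$ and $G=\SO^+(n,1)$. Let $k$ be a totally real number field with
embeddings $\sigma_1,\dots,\sigma_\nu$. Let $\bH$ be the special orthogonal group
of a quadratic form in $n+1$ variables over $k$ which has signature $(n,1)$ at
$\sigma_1$ and is definite at $\sigma_2,\dots,\sigma_\nu$. More generally, we
allow $\bH$ to be the special orthogonal group of a central simple $k$-algebra of
degree $n+1$ with an orthogonal involution, provided that the algebra splits at
each $\sigma_j$ and that the involution has these signatures there. We say that
$M$ is of \emph{classical type} if $\Gamma$ is the image under $\sigma_1$ of an
arithmetic subgroup of $\bH(k)$.

When $n$ is even, every closed orientable arithmetic hyperbolic $n$-manifold is
of classical type. When $n$ is odd and $n\neq 3,7$, each of them has a finite
cover of classical type (see \cite[Chapter 6]{VS} and \cite{Bo}). No congruence
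condition is imposed. Our main result is the following.

\begin{thm}\label{Thm:Main}
Let $M$ be a closed arithmetic hyperbolic manifold of classical type and
dimension $n\geq3$. For all large $T$ we have
\begin{equation}\label{Eq:MainMean}
\frac1T\int_T^{2T}|S(t)|\,dt\gg\frac{T^{n/2-1}}{\log T}.
\end{equation}
Moreover,
$$S(T)=\Omega_\pm\left(\frac{T^{n/2-1}}{\log T}\right).$$
\end{thm}

We deduce this from a limit theorem for the norms $e^{\ell(\gamma)}$, where
$\ell(\gamma)$ is the length of the closed geodesic $\gamma$. Let
$g_1,\dots,g_\nu$ be independent Haar distributed random matrices, with
$g_1\in\SO(n-1)$ and $g_2,\dots,g_\nu\in\SO(n+1)$, and consider the random
variable
$$\Y:=\tr g_1+\cdots+\tr g_\nu.$$
Let $\mathcal P(L)$ be the set of primitive oriented closed geodesics on $M$ of
length at most $L$.

\begin{thm}\label{Thm:Distribution}
Let $M$ be as in Theorem \ref{Thm:Main}. For every continuous function $F$ on
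$\R/\Z$ we have
$$\lim_{L\to\infty}\frac1{|\mathcal P(L)|}\sum_{\gamma\in\mathcal P(L)}
F\big(e^{\ell(\gamma)}\big)=\ex\big(F(-\Y)\big).$$
This limiting distribution is not the uniform distribution on $\R/\Z$.
\end{thm}

Thus the lengths near $L$ are unevenly spaced on the scale $e^{-L}$. Through the
trace formula, this forces oscillations in the spectrum at height $T\asymp e^L$.

\begin{rem}\label{Rem:Limit}
We do not determine the true order of $S(T)$. If the spectrum had Poisson
statistics on intervals of length up to about $1/\log T$, as is expected of
arithmetic surfaces, then the correct exponent would be $(n-1)/2$. Theorem
\ref{Thm:Main} falls short of this heuristic value by $1/2$, in every dimension.
\end{rem}

\subsection{Analogous results for all arithmetic manifolds of rank one}
Our next theorem shows that Selberg's bound holds with no restriction on the
symmetric space or on the arithmetic lattice.

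\begin{thm}\label{Thm:RankOne}
Let $X$ be any non-compact symmetric space of rank one. If $\Gamma$ is
arithmetic, then
$$S(T)=\Omega_\pm\left(\frac{T^{1/2}}{\log T}\right).$$
\end{thm}

By the arithmeticity theorems of Corlette \cite{Co} and Gromov and Schoen
\cite{GS}, this applies to every closed manifold modelled on a quaternionic
hyperbolic space of real dimension at least $8$, or on the Cayley hyperbolic
plane.

\subsection{Non-arithmetic manifolds}
A large arithmetic submanifold is already enough to give polynomial growth.

\begin{thm}\label{Thm:Hybrid}
Let $M$ be a closed orientable hyperbolic manifold of dimension $n\geq5$ which
contains an immersed closed totally geodesic arithmetic hypersurface. Then
$$S(T)=\Omega_\pm\left(\frac{T^{(n-4)/(2n+4)}}{\log T}\right).$$
\end{thm}

The hypothesis holds for the closed orientable non-arithmetic manifolds of Gromov
and Piatetski-Shapiro \cite{GPS}, since these are glued together along such
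hypersurfaces.

\subsection{Final remarks}
The proofs of Theorems \ref{Thm:RankOne} and \ref{Thm:Hybrid} follow Selberg's
idea, the additional ingredient being a general bound for the number of distinct
lengths (Lemma \ref{Lem:Lengths}). For particular families of hyperbolic
orbifolds, length multiplicities were studied by Marklof \cite{Mk}, by
Belolipetsky, Lal\'in, Murillo and Thompson \cite{BLMT}, and by Grebennikov
\cite{Gr}. Theorem \ref{Thm:Distribution} rests on an equidistribution theorem of
Parry and Pollicott \cite{PP}; for the holonomy alone see also Sarnak and
Wakayama \cite{SW}. Integrality is known to affect other hyperbolic counting
problems: see Phillips and Rudnick \cite{PR} for lattice points, and Balog,
Bir\'o, Cherubini and Laaksonen \cite{BBCL} for prime geodesics on the Picard
manifold.

\section{Properties of the random model}

We write $e(x):=e^{2\pi ix}$, and for $N\geq2$ we define
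$$\Phi_N(\xi):=\int_{\SO(N)}e(\xi\tr g)\,dg,$$
where $dg$ is the Haar probability measure. By independence we have
\begin{equation}\label{Eq:Characteristic}
\ex\big(e(\xi\Y)\big)=\Phi_{n-1}(\xi)\,\Phi_{n+1}(\xi)^{\nu-1}.
\end{equation}

\begin{pro}\label{Pro:Nonvanishing}
For each $N\geq2$ we have $\Phi_N(\xi)\neq0$ for all sufficiently large integers
$\xi$.
\end{pro}

\begin{proof}
A point $g$ is critical for the trace if and only if $\tr(gY)=0$ for all
skew-symmetric $Y$, that is, if and only if $g$ is symmetric. Hence the critical
set is the union of the conjugacy classes of the involutions
$g_b=\operatorname{diag}(I_a,-I_b)$, where $a+b=N$ and $b$ is even. Write a
skew-symmetric matrix in blocks as
$$Y=\begin{pmatrix}Y_1&Z\\-Z^t&Y_2\end{pmatrix}.$$
The diagonal blocks of $Y^2$ are $Y_1^2-ZZ^t$ and $Y_2^2-Z^tZ$. Therefore
$$\tr(g_be^Y)=a-b-\tfrac12\|Y_1\|^2+\tfrac12\|Y_2\|^2+O(\|Y\|^3),$$
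where $\|\cdot\|$ is the Hilbert--Schmidt norm. The kernel of the Hessian consists
of the directions $Z$, which form the tangent space to the conjugacy class of
$g_b$. So each critical manifold is non-degenerate, and along it the Hessian has
rank and signature
$$R_b:=\binom a2+\binom b2,\qquad
\Sigma_b:=\binom b2-\binom a2=\frac{(b-a)(N-1)}2.$$
The critical values are integers. The method of stationary phase now gives, for
integers $\xi\to+\infty$,
$$\Phi_N(\xi)=\sum_{\substack{0\leq b\leq N\\ b\text{ even}}}
e^{i\pi\Sigma_b/4}\,\xi^{-R_b/2}\big(c_b+O(1/\xi)\big),$$
with constants $c_b>0$.

The rank $R_b$ is a strictly increasing function of $|a-b|$. If $N$ is odd or
divisible by $4$, then exactly one even $b$ minimizes $|a-b|$, and its term
dominates the sum. If $N\equiv2\pmod4$, the minimum is attained at $b=N/2\pm1$,
where $\Sigma_b=\pm(N-1)$. The real part of the leading coefficient is then
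$$(c_{N/2-1}+c_{N/2+1})\cos\frac{\pi(N-1)}4,$$
which is non-zero because $N-1$ is odd.
\end{proof}

\section{The norms modulo one: Proof of Theorem \ref{Thm:Distribution}}

We need the following form of the Chebotarev theorem for compact group
extensions; see \cite{PP} and \cite[Chapter 8]{PP2}.

\begin{lem}[Parry--Pollicott]\label{Lem:PP}
Let $M$ be a closed negatively curved manifold, let $K$ be a compact connected
Lie group, and let $P$ be a smooth principal $K$-bundle over the unit tangent
bundle of $M$. Suppose that the geodesic flow lifts to a smooth topologically
mixing flow on $P$ which commutes with $K$. For a closed geodesic $\gamma$, let
$[\gamma]$ be the conjugacy class in $K$ of the holonomy of this flow around
$\gamma$. Then for every continuous class function $f$ on $K$ we have
$$\lim_{L\to\infty}\frac1{|\mathcal P(L)|}\sum_{\gamma\in\mathcal P(L)}
f([\gamma])=\int_Kf(g)\,dg.$$
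\end{lem}

\begin{proof}[Proof of Theorem \ref{Thm:Distribution}]
Let $\{a_t\}\subset G$ be the one-parameter group which induces the geodesic flow
on the unit tangent bundle $\Gamma\backslash G/\SO(n-1)$. Each
$\gamma\in\Gamma\setminus\{1\}$ is conjugate in $G$ to $a_{\ell(\gamma)}m_\gamma$
for some $m_\gamma\in\SO(n-1)$.

We regard $\Gamma$ as a subgroup of $\bH(k)$. The (reduced) trace of $\gamma$ lies
in $k$, and it is an algebraic integer because $\Gamma$ is arithmetic. Its trace
from $k$ to $\Q$ is thus a rational integer, which means that
\begin{equation}\label{Eq:Integrality}
e^{\ell(\gamma)}+e^{-\ell(\gamma)}+\tr m_\gamma
+\sum_{j=2}^\nu\tr\sigma_j(\gamma)\in\Z.
\end{equation}

Put $U:=\SO(n+1)^{\nu-1}$, and map $\Gamma$ to $U$ by
$\sigma=(\sigma_2,\dots,\sigma_\nu)$. We claim that $\sigma(\Gamma)$ is dense. The
group $\operatorname{Res}_{k/\Q}\bH$ is connected and almost $\Q$-simple, and its
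real points are non-compact. Hence $\Gamma$ is Zariski dense in it by Borel's
density theorem \cite{Bo}, and so $\sigma(\Gamma)$ is Zariski dense in $U$. The
closure of $\sigma(\Gamma)$ is a compact linear group, and is therefore real
algebraic. This proves the claim.

Now embed $\Gamma$ diagonally in $G\times U$, and consider the compact manifold
$P:=\Gamma\backslash(G\times U)$. Since $\Gamma$ is torsion-free, $P$ is a
principal bundle over $\Gamma\backslash G/\SO(n-1)$ with group
$K:=\SO(n-1)\times U$. Right translation by $a_t$ lifts the geodesic flow and
commutes with $K$. A $G$-invariant function in $L^2(P)$ comes from a
$\sigma(\Gamma)$-invariant function in $L^2(U)$, and is constant by the claim. It
follows from the Howe--Moore theorem \cite{HM} that $a_t$ is mixing for the Haar
measure on $P$. In particular it is topologically mixing.

The holonomy around $\gamma$ is, up to inversion, the class of
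$(m_\gamma,\sigma(\gamma))$, and inversion does not change the trace of an
orthogonal matrix. We apply Lemma \ref{Lem:PP} with
$$f(g_1,\dots,g_\nu)=F(-\tr g_1-\cdots-\tr g_\nu).$$
By \eqref{Eq:Integrality} and the uniform continuity of $F$ we have
$F(e^{\ell(\gamma)})=f([\gamma])+o(1)$ as $\ell(\gamma)\to\infty$, which gives the
stated limit. Finally, \eqref{Eq:Characteristic} and Proposition
\ref{Pro:Nonvanishing} show that $\ex(e(\xi\Y))\neq0$ for all large integers
$\xi$. Hence the limiting distribution is not uniform.
\end{proof}

\section{The trace formula and one-sided bounds for $S(T)$}

In this section $X$ is any non-compact symmetric space of rank one. We write the
eigenvalues of $M$ as $\rho^2+r_j^2$, with $r_j\geq0$ or $r_j\in i(0,\rho]$. The
finitely many $r_j$ of the second kind are called exceptional. For
$g\in C_c^\infty(\R)$ we put $\widehat g(r):=\int_\R g(u)e^{iru}\,du$. If $g$ is
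even, then Selberg's trace formula (see \cite{Ga}) states that
\begin{equation}\label{Eq:Trace}
\sum_j\widehat g(r_j)=\operatorname{vol}(M)\int_0^\infty\widehat g(r)\mu(r)\,dr
+\sum_\gamma A(\gamma)g(\ell(\gamma)).
\end{equation}
Here $\gamma$ runs over all oriented closed geodesics, and
\begin{equation}\label{Eq:Weights}
0<A(\gamma)=\frac{\ell(\gamma_0)}{|\det(I-P_\gamma)|^{1/2}}
=(1+o(1))\,\ell(\gamma_0)e^{-\rho\ell(\gamma)}
\quad\text{as }\ell(\gamma)\to\infty,
\end{equation}
where $\gamma_0$ is the primitive geodesic underlying $\gamma$ and $P_\gamma$ is
the linearized Poincar\'e map. We shall also use the trivial bound
$S(r)\ll(1+r)^n$ and the prime geodesic theorem \cite{Ma,Ga}
\begin{equation}\label{Eq:PGT}
|\mathcal P(L)|\sim\frac{e^{2\rho L}}{2\rho L}.
\end{equation}

\begin{lem}\label{Lem:Trace}
If $g\in C_c^\infty(\R)$ is even and $h=\widehat g$, then
$$\sum_\gamma A(\gamma)g(\ell(\gamma))
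=\sum_{r_j\ \mathrm{exceptional}}\big(h(r_j)-h(0)\big)
-\int_0^\infty S(r)h'(r)\,dr.$$
\end{lem}

\begin{proof}
In $-\int_0^\infty N(r)h'(r)\,dr$, each real $r_j$ contributes $h(r_j)$ and each
exceptional one contributes $h(0)$. We insert this in \eqref{Eq:Trace} and
integrate the Plancherel term by parts.
\end{proof}

The next lemma reduces our $\Omega_\pm$ results to lower bounds for $|S|$. For
$\theta>0$ we put
$$V_\theta(t):=\frac{(t+2)^\theta}{\log(t+2)},$$
and note that
\begin{equation}\label{Eq:Moderate}
V_\theta(r)\ll V_\theta(t)(1+|r-t|)^{\theta+1}\qquad(r,t\geq0).
\end{equation}

\begin{lem}\label{Lem:OneSided}
Let $\theta>0$, and suppose that the relation $S=\Omega_\pm(V_\theta)$ fails. Then
$$\int_t^{t+1}|S(r)|\,dr=o(V_\theta(t))\qquad\text{as }t\to\infty.$$
\end{lem}

\begin{proof}
By hypothesis there is a sign $\ep\in\{1,-1\}$ such that
$S_\ep:=\max(\ep S,0)$ is $o(V_\theta)$. Let $\ell_0$ be the length of the shortest
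closed geodesic, and let $\delta=\min(1,\ell_0/2)$. Choose an even non-negative
$b\in C_c^\infty((-\delta,\delta))$ with integral $2$, and put $f=\widehat b$. Then
$f$ is an even real Schwartz function, it is bounded in the strip
$|\operatorname{Im}r|\leq\rho$, and $f\geq2\cos1>1$ on $[0,1]$.

For $t\geq0$ the function
$$g(u):=-\frac{2\sin(tu)}u\,(b*b)(u)$$
is smooth, even and supported in $(-\ell_0,\ell_0)$, and $h=\widehat g$ satisfies
$$h'(r)=f(r-t)^2-f(r+t)^2.$$
In Lemma \ref{Lem:Trace} the sum over $\gamma$ vanishes. The exceptional terms are
$O(1)$ uniformly in $t$, since $h'$ is bounded in the strip. We also have
$\int_0^\infty|S(r)|f(r+t)^2\,dr\ll1$. Hence
$$\int_0^\infty S(r)f(r-t)^2\,dr\ll1.$$
Since $|S|=2S_\ep-\ep S$, we deduce that
$$\int_t^{t+1}|S(r)|\,dr\leq\int_0^\infty|S(r)|f(r-t)^2\,dr
=2\int_0^\infty S_\ep(r)f(r-t)^2\,dr+O(1).$$
This is $o(V_\theta(t))$ by \eqref{Eq:Moderate} and dominated convergence.
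\end{proof}

\section{Large values of $S(T)$: Proof of Theorem \ref{Thm:Main}}

By \eqref{Eq:Characteristic} and Proposition \ref{Pro:Nonvanishing} we may fix a
positive integer $\xi$ such that $\kappa:=\ex(e(\xi\Y))\neq0$. We also fix a
non-negative $w\in C_c^\infty((0,1/2))$ which is not identically zero. For large
$T$ we define $L$ by $T=2\pi\xi e^L$, and we apply Lemma \ref{Lem:Trace} with
$$g(u)=W(u)+W(-u),\qquad W(u):=w(u-L)\,e(-\xi e^u).$$

\subsection{The sum over closed geodesics}
By \eqref{Eq:Weights} and \eqref{Eq:PGT}, the imprimitive geodesics contribute
$O(1)$. For the primitive ones, Theorem \ref{Thm:Distribution} with
$F(x)=e(-\xi x)$ gives
$$\sum_{\gamma\in\mathcal P(u)}e\big(-\xi e^{\ell(\gamma)}\big)
=(\kappa+o(1))\frac{e^{2\rho u}}{2\rho u}.$$
Replacing $A(\gamma)$ by $\ell(\gamma)e^{-\rho\ell(\gamma)}$ introduces an error
$o(e^{\rho L})$. Partial summation against $ue^{-\rho u}w(u-L)$ then yields
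$$\sum_\gamma A(\gamma)g(\ell(\gamma))
=(\kappa+o(1))\,e^{\rho L}\int_\R w(v)e^{\rho v}\,dv.$$
Since $\rho=(n-1)/2$ and $e^L\asymp T$, we obtain for all large $T$
\begin{equation}\label{Eq:Geometric}
\Big|\sum_\gamma A(\gamma)g(\ell(\gamma))\Big|\gg T^{(n-1)/2}.
\end{equation}

\subsection{The spectral side}
We have $h(r)=\widehat W(r)+\widehat W(-r)$, where
$$\widehat W(r)=\int_\R w(v)e^{ir(L+v)}\exp(-iTe^v)\,dv.$$
If $r$ is complex with $|r|\leq\rho$, then repeated integration by parts gives
$\widehat W(r)\ll_Be^{\rho L}T^{-B}$ for every $B>0$. So the exceptional terms in
Lemma \ref{Lem:Trace} are $O(1)$.

For real $r$ we have
$$\widehat W'(r)=ie^{irL}\int_\R(L+v)w(v)e^{i\phi(v)}\,dv,
\qquad\phi(v):=rv-Te^v.$$
As $|\phi''|\geq T$ on the support of $w$, van der Corput's second derivative test
gives $\widehat W'(r)\ll LT^{-1/2}$. On this support $e^v$ stays in a compact
subset of $(1,2)$. Therefore, if $r\notin[T,2T]$, we have $|\phi'|\gg T+|r|$, while
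all the higher derivatives of $\phi$ are $O(T)$. In this case integration by parts
gives $\widehat W'(r)\ll_BL(T+|r|)^{-B}$.

Inserting these bounds in Lemma \ref{Lem:Trace} we get
$$\sum_\gamma A(\gamma)g(\ell(\gamma))
\ll1+\frac{\log T}{\sqrt T}\int_T^{2T}|S(r)|\,dr.$$
A comparison with \eqref{Eq:Geometric} proves \eqref{Eq:MainMean}.

Finally, let $\theta=n/2-1>0$. If $S$ were not $\Omega_\pm(V_\theta)$, then Lemma
\ref{Lem:OneSided} would give $\int_T^{2T}|S(r)|\,dr=o(TV_\theta(T))$,
contradicting \eqref{Eq:MainMean}. This completes the proof of Theorem
\ref{Thm:Main}.\qed

\section{Other manifolds of rank one: Proofs of Theorems \ref{Thm:RankOne} and
\ref{Thm:Hybrid}}

\subsection{The number of distinct lengths}
We first show that the number of different lengths on an arithmetic manifold is,
after passing to a finite cover, at most about the square root of the number of
closed geodesics. Following Steinberg \cite{St}, we use the fundamental characters
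as coordinates on the semisimple conjugacy classes.

\begin{lem}\label{Lem:Lengths}
Let $X$ be a non-compact symmetric space of rank one. If $\Gamma$ is arithmetic,
then $M$ has a finite cover on which the closed geodesics have $O(e^{\rho L})$
distinct lengths in $[0,L]$.
\end{lem}

\begin{proof}
Since $\Gamma$ is arithmetic, there are a simply connected semisimple $\Q$-group
$\mathbf G$ and a surjective homomorphism $p:\mathbf G(\R)\to G$ with compact
kernel, such that $\Gamma_1:=\Gamma\cap p(\mathbf G(\Z))$ has finite index in
$\Gamma$. We consider the cover $\Gamma_1\backslash X$.

The Lie algebra of $G$ is an ideal in that of $\mathbf G(\R)$. Let $H$ be an
element of this ideal which generates a translation of unit speed along a geodesic
of $X$. Then $\operatorname{ad}H$ is diagonalizable over $\R$, and the sum of its
positive eigenvalues is $2\rho$. Choose a Cartan subalgebra of the Lie algebra of
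$\mathbf G(\mathbb C)$ containing $H$, and a system of positive roots for which $H$
is dominant. Let $\omega_1,\dots,\omega_s$ be the fundamental weights and let
$\chi_1,\dots,\chi_s$ be the characters of the corresponding representations. The
sum of the fundamental weights is half the sum of the positive roots. Hence
\begin{equation}\label{Eq:Rho}
\omega_i(H)\geq0,\qquad\sum_{i=1}^s\omega_i(H)=\rho.
\end{equation}

Let $\gamma\in\mathbf G(\Z)$ be such that $p(\gamma)\in\Gamma_1$ has translation
length $\ell\in(0,L]$. Then $\gamma$ is conjugate in $\mathbf G(\R)$ to
$\exp(\ell H)m$, where $m$ centralizes $H$ and lies in a compact subgroup. The
eigenvalues of $\gamma$ in the $i$-th fundamental representation thus have modulus
at most $e^{\ell\omega_i(H)}$, and so
\begin{equation}\label{Eq:Box}
|\chi_i(\gamma)|\leq B_i:=\chi_i(1)e^{L\omega_i(H)}.
\end{equation}

The group $\operatorname{Gal}(\overline\Q/\Q)$ permutes the fundamental
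characters, in such a way that $\tau(\chi_i(\gamma))=\chi_{\tau(i)}(\gamma)$.
Moreover $\chi_i(\gamma)$ is an algebraic integer, because $\mathbf G(\Z)$
preserves a lattice in every rational representation of $\mathbf G$. Let $I$ be a
Galois orbit of indices, let $i\in I$, and let $E$ be the fixed field of the
stabilizer of $i$. Then $\chi_i(\gamma)$ is an integer of $E$, and its images under
the embeddings of $E$ are the numbers $\chi_j(\gamma)$ with $j\in I$. The integers
of $E$ form a lattice in $E\otimes\R$, and every $B_j$ is at least $1$. So
\eqref{Eq:Box} leaves $O(\prod_{j\in I}B_j)$ possibilities for
$(\chi_j(\gamma))_{j\in I}$. Multiplying over the orbits and using \eqref{Eq:Rho},
we find that the vector $(\chi_1(\gamma),\dots,\chi_s(\gamma))$ takes
$O(e^{\rho L})$ values.

It remains to note that this vector determines $\ell$. Indeed, the $\chi_i$
generate the ring of regular class functions on $\mathbf G$ (see \cite{St}), so the
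vector determines the characteristic polynomial of $\operatorname{Ad}\gamma$. The
spectral radius of $\operatorname{Ad}\gamma$ is $e^{c\ell}$, where $c>0$ is the
largest eigenvalue of $\operatorname{ad}H$.
\end{proof}

\subsection{From multiplicities to large values}

\begin{pro}\label{Pro:General}
Let $M'$ be a closed arithmetic locally symmetric manifold of rank one with
entropy $2\rho'$, and suppose that there is a totally geodesic isometric immersion
$M'\to M$. If $2\rho/3<\rho'\leq\rho$, then the remainder of $M$ satisfies
$$S(T)=\Omega_\pm\left(\frac{T^\theta}{\log T}\right),\qquad\text{where }
\theta:=\frac{3\rho'-2\rho}{2(4\rho-3\rho')}.$$
\end{pro}

\begin{proof}
We replace $M'$ by the cover given by Lemma \ref{Lem:Lengths}. For $\ell>0$ let
$$m(\ell):=\sum_{\gamma:\,\ell(\gamma)=\ell}\ell(\gamma_0),$$
the sum being over the oriented closed geodesics of $M$, and define $m'(\ell)$ in
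the same way for $M'$. Thus $m(\ell)$ is the total length of the orbits of the
geodesic flow which are fixed by the flow at time $\ell$. The induced map of unit
tangent bundles commutes with the geodesic flows, and its fibres have bounded
cardinality since $M'$ is compact. Hence $m(\ell)\gg m'(\ell)$.

Fix a non-negative $w\in C_c^\infty((-1,2))$ which equals $1$ on $[0,1]$. For large
$L$ and real $t$ we put
$$D(t):=\sum_\ell a(\ell)e^{-it\ell},\qquad
a(\ell):=w(\ell-L)\sum_{\gamma:\,\ell(\gamma)=\ell}A(\gamma)\geq0.$$
By \eqref{Eq:PGT} applied to $M'$ we have
$\sum_{L\leq\ell\leq L+1}m'(\ell)\gg e^{2\rho'L}$, and by Lemma \ref{Lem:Lengths}
this sum has $O(e^{\rho'L})$ non-zero terms. It follows from \eqref{Eq:Weights} and
the Cauchy--Schwarz inequality that
$$\sum_\ell a(\ell)^2\gg e^{-2\rho L}\sum_{L\leq\ell\leq L+1}m'(\ell)^2
\gg e^{(3\rho'-2\rho)L}.$$
Let $T:=Ce^{(4\rho-3\rho')L}$, where $C\geq1$ is a constant to be chosen. Since the
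$a(\ell)$ are non-negative, we may discard the off-diagonal terms to obtain
\begin{equation}\label{Eq:Lower}
\begin{aligned}
J:=\int_\R|D(t)|^2e^{-t^2/T^2}\,dt
&=\sqrt\pi\,T\sum_{\ell_1,\ell_2}a(\ell_1)a(\ell_2)e^{-T^2(\ell_1-\ell_2)^2/4}\\
&\geq c_1Ce^{2\rho L},
\end{aligned}
\end{equation}
where $c_1>0$ does not depend on $C$ or $L$.

To bound $J$ from above we use Lemma \ref{Lem:Trace} with $g(u)=W(u)+W(-u)$, where
now $W(u)=w(u-L)e^{-itu}$. In this case
$\widehat W(r)=e^{i(r-t)L}\widehat w(r-t)$, and $\widehat w$ decays rapidly in
horizontal strips. Therefore
$$D(t)\ll\frac{e^{\rho L}}{1+t^2}+L\,\Lambda(|t|),\qquad\text{where }
\Lambda(t):=\int_0^\infty\frac{|S(r)|}{(1+|r-t|)^{n+5}}\,dr.$$
Suppose that the proposition is false. Then Lemma \ref{Lem:OneSided} and
\eqref{Eq:Moderate} imply that $\Lambda(t)=o(V_\theta(t))$. Hence, for fixed $C$ and
$L\to\infty$, we have
$$J\leq c_2e^{2\rho L}+o\big(L^2\,T\,V_\theta(T)^2\big),$$
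where $c_2$ does not depend on $C$. Since $1+2\theta=2\rho/(4\rho-3\rho')$, we have
$$L^2\,T\,V_\theta(T)^2\asymp T^{1+2\theta}\asymp e^{2\rho L}.$$
Thus $J\leq(c_2+o(1))e^{2\rho L}$, which contradicts \eqref{Eq:Lower} if we choose
$C>c_2/c_1$.
\end{proof}

Theorem \ref{Thm:RankOne} is the case $M'=M$ of Proposition \ref{Pro:General}, for
which $\theta=1/2$. In Theorem \ref{Thm:Hybrid} we have $\rho=(n-1)/2$ and
$\rho'=(n-2)/2$. The condition $\rho'>2\rho/3$ then holds for $n\geq5$, and
$\theta=(n-4)/(2n+4)$, as required.

\end{document}
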